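\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title[The Schatten spectrum and fractal uncertainty]{The Schatten spectrum and fractal uncertainty for dilated Cantor sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the fractal uncertainty principle for a Cantor set of dimension $\delta$ in an integer base holds with the largest possible exponent, $(1-\delta)/2$, after any irrational dilation. This settles a conjecture of Dyatlov in a sharp form. The proof uses the \emph{Schatten spectrum}, a family of exponents analogous to the Fourier spectrum which interpolates between the operator norm and the Hilbert--Schmidt norm. As an application, open quantum baker's maps have a spectral gap of at least $(1-\delta)/2-o(1)$ along a set of matrix sizes of density one.
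\end{abstract}

\maketitle

\tableofcontents

\section{The Schatten spectrum: definition and basic properties}

A fractal uncertainty principle limits how well a function and its Fourier transform can both concentrate near fractal sets. Its strength is measured by an exponent, which controls spectral gaps of hyperbolic surfaces and of open quantum maps \cite{DZ,DJ,BD}. For a Cantor set of dimension $\delta\in(0,1)$ this exponent lies between $\max\{0,1/2-\delta\}$ and $(1-\delta)/2$, and its position in that range is a matter of arithmetic. For Cantor sets in base $M$ it always exceeds the lower end, but the gain can be exponentially small in $M$. Dyatlov \cite{dyatlov} conjectured that a generic dilation produces a gain which depends on $\delta$ alone.

In this paper we prove the conjecture, for every irrational dilation and with the best possible exponent. Let $X_k$ be the set of integers whose $k$ digits in base $M$ all belong to a fixed alphabet of size $M^\delta$. We show that, for every irrational $\alpha$,
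\[
\Big\| \big( M^{-k/2} e^{2\pi i \alpha xy/M^k} \big)_{x,y\in X_k} \Big\|_{\ell^2\to\ell^2} = M^{-k(1-\delta)/2+o(k)}.
\]
In other words, up to a subexponential factor the norm of this matrix equals the norm of one of its columns.

Our approach resembles Fraser's Fourier spectrum \cite{fraser}, which replaces a pointwise bound on a Fourier transform by $L^{2/\theta}$ averages. These averages respond to convolution in a way that the supremum does not, and the supremum is recovered by continuity at $\theta=0$. We take the same averages of the singular values of a matrix. The resulting spectrum is concave and continuous (Theorem \ref{basic}), and the underlying norms are submultiplicative (Theorem \ref{split}). The submultiplicative inequality carries an extra factor, which is an average of the Fourier transform of an auxiliary probability measure. If the spectrum is not optimal, then high moments of this Fourier transform are almost as small as they can be (Theorem \ref{flat}). For irrational $\alpha$ the extra factor is then exponentially small, which is impossible. This determines the whole spectrum (Theorem \ref{main}) and proves the conjecture (Corollary \ref{conj}). We end with the application to open quantum baker's maps (Theorem \ref{baker}).

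Several ideas are borrowed. The scheme of playing flattening under convolution against a separation property is that of Hochman \cite{hochman} and Shmerkin \cite{shmerkin} for self-similar measures, and the one deep result we use is Shmerkin's inverse theorem. Submultiplicativity of the operator norm for $\alpha=1$ is due to Dyatlov and Jin \cite{DJ}. The use of the Lieb--Thirring inequality to separate tensor factors follows King \cite{king}. That every irrational number gives enough separation along a subsequence of scales was observed by Shmerkin and Solomyak, see \cite{hochman}.

\subsection{Background: Cantor sets, uncertainty, and dilations}

We write $e(t)=e^{2\pi i t}$. The notation $A\lesssim B$ means $A\leq CB$, where $C$ may depend on fixed parameters but never on the scale parameters $k,m,n,N$.

Fix an integer $M\geq 2$ and non-empty alphabets $\A,\B\subseteq\{0,\dots,M-1\}$. Let
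\[
X_k=\Big\{\sum_{i=0}^{k-1}a_iM^i : a_i\in\A\Big\},\qquad Y_k=\Big\{\sum_{i=0}^{k-1}b_iM^i : b_i\in\B\Big\},
\]
and define $\delta_X,\delta_Y$ by $|\A|=M^{\delta_X}$ and $|\B|=M^{\delta_Y}$. For $\alpha\in\mathbb{R}$ let
\[
T_k=T_k(\alpha)=\big(M^{-k/2}e(\alpha xy/M^k)\big)_{x\in X_k,\,y\in Y_k}.
\]
Transposition exchanges the two alphabets, so \emph{we assume throughout that $\delta_X\leq\delta_Y$}. When $\A=\B$ we write $\delta$ for the common dimension. For $\alpha=1$ the matrix $T_k$ is a submatrix of the unitary discrete Fourier transform, up to complex conjugation. In general $\alpha$ dilates one Cantor set relative to the other.

Suppose $\A=\B$ and $0<\delta<1$. Dyatlov and Jin \cite{DJ} proved that $T_k(1)$ has operator norm $O(M^{-\beta k})$ for some $\beta>\max\{0,1/2-\delta\}$. The same holds for $1\leq\alpha\leq M$ by the general results of \cite{BD,DJ2}. In all of these results $\beta$ depends on $M$, and for $\alpha=1$ it must. Indeed, Kangabire \cite{kangabire} found alphabets with $\delta>1/2$ whose exponent is exponentially small in $M$. The problem we solve is the following, from \cite[Section 4]{dyatlov}.

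\medskip
\noindent\textbf{Conjecture} (Dyatlov)\textbf{.} \emph{Suppose $\A=\B$ and $0<\delta<1$. There is $\beta>\max\{0,1/2-\delta\}$, depending only on $\delta$, such that $T_k(\alpha)$ has operator norm $O(M^{-\beta k})$ for generic $\alpha\in[1,M]$.}
\medskip

The closest earlier result known to us is also in \cite{kangabire}. It gives exponents close to $(1-\delta)/2$ for a particular family of alphabets with $\delta\leq 1/2$ and $M$ large, under a Diophantine condition on the dilation. In a related direction, Eswarathasan and Han \cite{EH} obtained exponents close to $1/2-3\delta/4$ for random alphabets with $\delta<2/3$, $M$ large and $\alpha=1$. We know of no earlier bound which is uniform over all alphabets when $\delta$ is close to $1$.

For a matrix $T$ and $1\leq p\leq\infty$, the Schatten norm $\|T\|_p$ is the $\ell^p$ norm of the singular values of $T$. Thus $\|T\|_\infty$ is the operator norm. These norms are unitarily invariant and satisfy H\"older's inequality. We need two further classical inequalities. The Araki--Lieb--Thirring inequality \cite{araki} states that, for positive semidefinite matrices $A,B$ and $r\geq1$, $s>0$,
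\begin{equation}\label{alt}
\tr\big[(A^{1/2}BA^{1/2})^{rs}\big]\leq\tr\big[(A^{r/2}B^rA^{r/2})^{s}\big].
\end{equation}
The large sieve \cite{montgomery} states that, if the points $t_j$ are $\rho$-separated modulo $1$ and $I$ is a set of $n$ consecutive integers, then
\begin{equation}\label{sieve}
\sum_j\Big|\sum_{x\in I}c_xe(xt_j)\Big|^2\leq(n+\rho^{-1})\sum_{x\in I}|c_x|^2.
\end{equation}

\subsection{The Schatten spectrum}

The Fourier spectrum of a measure $\mu$ at $\theta$ is defined through weighted integrals of $|\widehat\mu|^{2/\theta}$. On a finite cyclic group, the numbers $|\widehat\mu(z)|$ are the singular values of convolution by $\mu$. There is an analogous definition for matrices which are not convolutions. For $\theta\in[0,1]$, the \emph{Schatten spectrum} at $\theta$ is
\[
\beta^\theta=\beta^\theta(\alpha)=\liminf_{k\to\infty}\frac{\log\|T_k(\alpha)\|_{2/\theta}}{-k\log M},
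\]
where $2/0=\infty$. Then $\beta^0$ is the uncertainty exponent, that is, the supremum of those $\beta$ for which $\|T_k\|_\infty\lesssim M^{-\beta k}$. At the other endpoint the Hilbert--Schmidt norm sees only the dimensions, and
\[
\beta^1=\frac{1-\delta_X-\delta_Y}{2}.
\]

\subsection{Analytic properties: concavity, continuity, stability}

The first result is the counterpart of \cite[Theorems 1.1 and 1.3]{fraser}.

\begin{thm}\label{basic}
The function $\theta\mapsto\beta^\theta$ is concave and satisfies
\[
\beta^\theta\leq\beta^0\leq\beta^\theta+\theta\delta_X/2.
\]
In particular, it is continuous at $\theta=0$. Moreover, for all $k$ and all $\theta\in[0,1]$,
\begin{equation}\label{lower}
\|T_k\|_{2/\theta}\geq M^{-k(1-\delta_Y-\theta\delta_X)/2},
\end{equation}
and so $\beta^\theta\leq(1-\delta_Y-\theta\delta_X)/2$.
\end{thm}

\begin{proof}
By H\"older's inequality $\theta\mapsto\log\|T_k\|_{2/\theta}$ is convex, and a lower limit of concave functions is concave. Since $T_k$ has rank at most $|X_k|$,
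\[
\|T_k\|_\infty\leq\|T_k\|_{2/\theta}\leq|X_k|^{\theta/2}\|T_k\|_\infty
\quad\text{and}\quad
\|T_k\|_2\leq|X_k|^{(1-\theta)/2}\|T_k\|_{2/\theta}.
\]
The remaining claims follow because $\|T_k\|_2^2=M^{-k}|X_k||Y_k|$.
\end{proof}

We will often discard a bounded term from a phase. This is justified by the following standard lemma.

\begin{lma}\label{phase}
Let $T=(T(x,y))$ be a matrix and let $a_x,b_y$ be real numbers with $|a_x|\leq1$ and $|b_y|\leq b$. Then, for $1\leq p\leq\infty$,
\[
\big\|\big(e(a_xb_y)T(x,y)\big)\big\|_p\leq e^{2\pi b}\|T\|_p.
\]
\end{lma}

\begin{proof}
The matrix on the left is $\sum_{j\geq0}\frac{(2\pi i)^j}{j!}\diag(a_x)^j\,T\,\diag(b_y)^j$.
\end{proof}

\section{Gram matrices, coherence, and submultiplicativity}

In this section and the next, $\alpha\in\mathbb{R}$ and $\theta\in(0,1/2]$ are fixed, and $q=1/\theta\geq2$. For a finitely supported probability measure $\sigma$ on $\mathbb{R}$, let
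\[
G_k(\sigma)=\Big(\int e((x-x')t)\,d\sigma(t)\Big)_{x,x'\in X_k}.
\]
This matrix is positive semidefinite and has trace $|X_k|$. On any finite set of integers, write $U_t=\diag(e(xt))$. Then
\begin{equation}\label{conv}
G_k(\sigma*\zeta)=\int U_tG_k(\sigma)U_t^*\,d\zeta(t).
\end{equation}
Hence $\|G_k(\sigma)\|_q$ does not increase under convolution of $\sigma$, and is unchanged by translation of $\sigma$.

Let $\nu_k$ be the law of $\alpha y/M^k$, with $y$ uniform in $Y_k$. Put
\[
V_k=|Y_k|^{-1/2}\big(e(\alpha xy/M^k)\big)_{x\in X_k,\,y\in Y_k},\qquad G_k=V_kV_k^*=G_k(\nu_k),\qquad H_k=V_k^*V_k.
\]
Since $V_k$ is a multiple of $T_k$,
\begin{equation}\label{norms}
\|G_k\|_q=\|H_k\|_q=M^{(1-\delta_Y)k}\|T_k\|_{2q}^2.
\end{equation}

\subsection{Coherence measures}

Let $P\neq0$ be a positive semidefinite matrix indexed by a finite set of integers. Define its \emph{coherence measure} $p_P$, and the Fourier transform $f_P$ of this measure, by
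\[
p_P(u)=\frac{1}{\tr P^q}\sum_{x-x'=u}|P^{q/2}(x,x')|^2,\qquad f_P(t)=\sum_{u\in\Z}p_P(u)e(ut).
\]
Then $p_P$ is a symmetric probability measure on $\Z$. Expanding the trace gives
\begin{equation}\label{overlap}
f_P(t)=\frac{\tr(P^{q/2}U_tP^{q/2}U_t^*)}{\tr P^q},
\end{equation}
and so $0\leq f_P\leq1$. The next lemma says that averaging over a set where $f_P$ is large cannot reduce $\|P\|_q$ by much. We write $\diag P$ for the diagonal part of $P$.

\begin{lma}\label{coherence}
For every probability measure $\zeta$ on $\mathbb{R}$,
\begin{equation}\label{coh1}
\Big(\int f_P\,d\zeta\Big)^2\leq\frac{\big\|\int U_tPU_t^*\,d\zeta(t)\big\|_q}{\|P\|_q}.
\end{equation}
In particular,
\begin{equation}\label{coh2}
\max_u p_P(u)^2\leq\frac{\|\diag P\|_q}{\|P\|_q}.
\end{equation}
\end{lma}

\begin{proof}
Let $v_i$ be an orthonormal basis of eigenvectors of $P$ with eigenvalues $\lambda_i$, and put $c_{ij}=|\langle v_i,U_tv_j\rangle|^2$. For $a,b>0$ we have $\tr(P^aU_tP^bU_t^*)=\sum_{i,j}\lambda_i^a\lambda_j^bc_{ij}$. By the Cauchy--Schwarz inequality,
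\[
\tr(P^{q/2}U_tP^{q/2}U_t^*)^2\leq\tr(P^{q-1}U_tPU_t^*)\,\tr(PU_tP^{q-1}U_t^*).
\]
The last factor is at most $\tr P^q$ by H\"older's inequality, and so
\[
f_P(t)^2\leq\frac{\tr(P^{q-1}U_tPU_t^*)}{\|P\|_q^q}.
\]
Integrating in $t$ and applying Jensen's and H\"older's inequalities gives \eqref{coh1}. Since $f_P\geq0$, we have $p_P(u)\leq\int_0^1f_P$ for all $u$. Thus \eqref{coh2} is the case where $\zeta$ is Lebesgue measure on $[0,1]$.
\end{proof}

\subsection{Splitting the scales}

The first part of the next theorem is a general submultiplicative inequality. The second part refines it for the measures $\nu_k$, and the additional factor there is the source of all our gains.

\begin{thm}\label{split}
Let $n,m\geq1$.
\begin{enumerate}
\item Let $\omega,t_1,t_2$ be random variables taking finitely many values, such that $t_1\in\mathbb{R}$ is a function of $\omega$ and $t_2\in[-b,b]$. Let $\sigma$ and $\sigma_1$ be the laws of $t_1+M^{-n}t_2$ and $t_1$, and let $\sigma_\omega$ be the conditional law of $t_2$ given $\omega$. Then
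\[
\|G_{n+m}(\sigma)\|_q\leq e^{4\pi b}\,\|G_n(\sigma_1)\|_q\,\max_\omega\|G_m(\sigma_\omega)\|_q.
\]
\item We have
\[
\|G_{n+m}\|_q\leq e^{4\pi|\alpha|}\,\|G_n\|_q\,\|G_m\|_q\,\Big(\sum_{u\in\Z}p_{H_n}(u)f_{G_m}(\alpha u)\Big)^{\theta}.
\]
\end{enumerate}
\end{thm}

\begin{proof}
In the setting of (1) we have $G_{n+m}(\sigma)=VV^*$, where $V$ has rows indexed by $x\in X_{n+m}$, columns indexed by the values of $(\omega,t_2)$, and entries
\[
\mathbb{P}(\omega,t_2)^{1/2}\,e\big(x(t_1+M^{-n}t_2)\big).
\]
Write $x=x_1+M^nx_2$ with $x_1\in X_n$ and $x_2\in X_m$. Then
\[
x(t_1+M^{-n}t_2)=x_1t_1+x_2(M^nt_1+t_2)+(M^{-n}x_1)t_2.
\]
Let $\widetilde V$ be obtained from $V$ by omitting the last term of this phase. Lemma \ref{phase} gives
\begin{equation}\label{drop}
\|G_{n+m}(\sigma)\|_q=\|V\|_{2q}^2\leq e^{4\pi b}\|\widetilde V\widetilde V^*\|_q.
\end{equation}
Define
\[
W=\big(\mathbb{P}(\omega)^{1/2}e(x_1t_1)\big)_{x_1,\omega},\qquad H=W^*W,\qquad P_\omega=U_{M^nt_1}G_m(\sigma_\omega)U_{M^nt_1}^*.
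\]
Note that $WW^*=G_n(\sigma_1)$. Let $\mathbf{H}=H\otimes I$, where $I$ is the identity on $\ell^2(X_m)$, and let $\mathbf{P}$ be the block diagonal matrix with blocks $P_\omega$. Then
\[
\widetilde V\widetilde V^*=(W\otimes I)\,\mathbf{P}\,(W\otimes I)^*,
\]
which has the same non-zero eigenvalues as $\mathbf{H}^{1/2}\mathbf{P}\mathbf{H}^{1/2}$. By \eqref{alt} with $r=q/2$ and $s=2$,
\begin{equation}\label{key}
\begin{split}
\|\widetilde V\widetilde V^*\|_q^q&\leq\tr\big(\mathbf{H}^{q/2}\mathbf{P}^{q/2}\mathbf{H}^{q/2}\mathbf{P}^{q/2}\big)\\
&=\sum_{\omega,\omega'}|H^{q/2}(\omega,\omega')|^2\,\tr\big(P_\omega^{q/2}P_{\omega'}^{q/2}\big).
\end{split}
\end{equation}
Now $\sum_{\omega,\omega'}|H^{q/2}(\omega,\omega')|^2=\|G_n(\sigma_1)\|_q^q$. By the Cauchy--Schwarz inequality, each trace in the last sum is at most $\max_\omega\|G_m(\sigma_\omega)\|_q^q$. With \eqref{drop}, this proves (1).

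For (2), take $\omega=y$ uniform in $Y_n$, $t_1=\alpha y/M^n$, and $t_2$ independent of $y$ with law $\nu_m$. Then $\sigma=\nu_{n+m}$, $H=H_n$ and $P_y=U_{\alpha y}G_mU_{\alpha y}^*$. By \eqref{overlap},
\[
\tr\big(P_y^{q/2}P_{y'}^{q/2}\big)=f_{G_m}(\alpha(y-y'))\,\|G_m\|_q^q.
\]
Substituting this in \eqref{key} proves (2).
\end{proof}

\begin{cor}\label{fekete}
The limit
\[
\varphi=\lim_{k\to\infty}\frac{\log\|G_k\|_q}{k\log M}
\]
exists, and $\|G_k\|_q\gtrsim M^{\varphi k}$. Moreover, $2\beta^\theta=1-\delta_Y-\varphi$.
\end{cor}

\begin{proof}
By Theorem \ref{split} (2), the sequence $\log(e^{4\pi|\alpha|}\|G_k\|_q)$ is subadditive, and it is non-negative. Apply Fekete's lemma and \eqref{norms}.
\end{proof}

We write
\[
g=\varphi-\theta\delta_X.
\]
Theorem \ref{basic} shows that $g\geq0$, and $g=0$ precisely when $\beta^\theta$ attains the upper bound given there.

\section{Convolutions and flattening}

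In this section we show that $g>0$ forces the coherence measure of $G_m$ to be almost uniform after boundedly many convolutions with itself.

\begin{thm}\label{flat}
Suppose $g>0$. For every $\eta>0$ there is an even integer $K\geq2$ such that, for all $m\geq1$,
\[
\int_0^1f_{G_m}(t)^K\,dt\lesssim M^{-(1-\eta)m}.
\]
\end{thm}

After rescaling $p_{G_m}$ to $[-1,1]$, this is a finite scale version of the statement that its Fourier spectrum has slope $1$ at the origin. By \cite[Section 6]{fraser}, that property makes a measure increase, under convolution, every Sobolev dimension smaller than $1$.

The proof has two parts. If the integral is large, then $f_{G_m}$ is large on a set which branches almost fully at many scales. On the other hand, convolving $\nu_m$ with the uniform measure on such a set reduces $\|G_m(\nu_m)\|_q$ exponentially. Lemma \ref{coherence} shows that these cannot both happen.

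\subsection{Uniform sets}

Let $D,\ell\geq1$ be integers. A non-empty set $A\subseteq2^{-\ell D}\Z\cap[0,1)$ is \emph{$(D,\ell)$-uniform}, with branching numbers $R_0,\dots,R_{\ell-1}$, if the following holds for $0\leq s<\ell$: every dyadic interval of length $2^{-sD}$ which meets $A$ contains exactly $R_s$ dyadic intervals of length $2^{-(s+1)D}$ which meet $A$. Given $\eps>0$, we put
\[
\mathcal{S}_\eps(A)=\{s : R_s\geq2^{(1-\eps)D}\}.
\]
For a finitely supported measure $\mu$, write $\|\mu\|_2^2=\sum_t\mu(t)^2$. We use the following part of Shmerkin's inverse theorem, in the case where the exponent is $2$ and the two measures coincide.

\begin{prop}[{\cite[Theorem 2.1]{shmerkin}}]\label{inverse}
For every $\eps>0$ and $D_0\geq1$ there are $D\geq D_0$ and $\eps'>0$ such that the following holds for all sufficiently large $\ell$. Let $Q=2^{\ell D}$, and let $\mu$ be a probability measure on $Q^{-1}\Z\cap[0,1)$ with $\|\mu*\mu\|_2\geq Q^{-\eps'}\|\mu\|_2$. Then there is a set $A\subseteq\operatorname{spt}\mu$ such that:
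\begin{enumerate}
\item $\|\mu|_A\|_2\geq Q^{-\eps}\|\mu\|_2$, and $\mu(t)\leq2\mu(t')$ for all $t,t'\in A$;
\item some translate $A'$ of $A$ is $(D,\ell)$-uniform, and
\[
2^{D|\mathcal{S}_\eps(A')|}\geq Q^{-\eps}\|\mu\|_2^{-2}.
\]
\end{enumerate}
\end{prop}

The next lemma gives the gain from convolution with a uniform set.

\begin{lma}\label{tree}
For every $\eps>0$ there is $D_0$ with the following property. Suppose $D\geq D_0$ and $2^{\ell D}\leq M^m<2^{(\ell+1)D}$. Let $\zeta$ be the uniform probability measure on a $(D,\ell)$-uniform set $A$. Then
\[
\|G_m(\nu_m*\zeta)\|_q\lesssim M^{(\varphi+2\eps)m}\,2^{-gD|\mathcal{S}_\eps(A)|/2},
\]
where the implicit constant may depend on $D$, but not on $m$ or $A$.
\end{lma}

\begin{proof}
Define $d$ by $M^d=2^D$. We may assume $d\geq2$. Put
\[
k_s=\lfloor sd\rfloor,\qquad L_s=k_{s+1}-k_s,\qquad r_s=M^{k_s}2^{-sD}\in(1/M,1].
\]
Then $|L_s-d|<1$ and $0\leq m-k_\ell<d+1$.

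A random point with law $\zeta$ can be written as $\sum_{s<\ell}2^{-sD}\tau_s$. Here, conditionally on $\tau_0,\dots,\tau_{s-1}$, the variable $\tau_s$ is uniform on $R_s$ points of $2^{-D}\{0,\dots,2^D-1\}$. Therefore $\nu_m*\zeta$ is the law of
\[
\sum_{s<\ell}M^{-k_s}(y_s+r_s\tau_s)+M^{-k_\ell}y_\ell.
\]
The variables $y_s$ are independent of each other and of the $\tau_s$. For $s<\ell$ the law of $y_s$ is $\nu_{L_s}$, and $y_\ell$ has law $\nu_{m-k_\ell}$ (it is absent if $m=k_\ell$). We apply Theorem \ref{split} (1) repeatedly, removing the last summand each time and taking $\omega$ to be the list of all earlier variables. With $C_1=e^{4\pi(|\alpha|+1)}$, this gives
\begin{equation}\label{product}
\|G_m(\nu_m*\zeta)\|_q\leq C_1M^{d+1}\prod_{s<\ell}\Big(C_1\max_{\zeta_s}\|G_{L_s}(\nu_{L_s}*\zeta_s)\|_q\Big),
\end{equation}
where $\zeta_s$ ranges over the conditional laws of $r_s\tau_s$. The factor $M^{d+1}$ bounds the trace of the matrix associated with $y_\ell$.

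By \eqref{conv} and the definition of $\varphi$, if $D_0$ is large then the factor indexed by $s$ in \eqref{product} is at most
\[
C_1\|G_{L_s}\|_q\leq M^{(\varphi+2\eps)L_s}.
\]
Now suppose $s\in\mathcal{S}_\eps(A)$. Then $\zeta_s$ is at most $2^{\eps D}$ times the uniform probability measure on $r_s2^{-D}\{0,\dots,2^D-1\}$. The points of this progression are $r_s2^{-D}$-separated modulo $1$, so \eqref{sieve} gives
\[
\|G_{L_s}(\zeta_s)\|_\infty\leq2^{\eps D}2^{-D}\big(M^{L_s}+2^D/r_s\big)\leq2M\,2^{\eps D}.
\]
Using \eqref{conv} again, if $D_0$ is large then the factor indexed by $s$ is at most
\[
C_1\max_{\zeta_s}\|G_{L_s}(\zeta_s)\|_q\leq2C_1M\,2^{\eps D}|X_{L_s}|^{\theta}\leq M^{(\varphi-g+2\eps)L_s}.
\]
The lemma follows, since $\sum_{s<\ell}L_s\leq m$ and $M^{L_s}\geq2^{D/2}$.
\end{proof}

\subsection{Proof of Theorem \ref{flat}}

Let $\eps=\eta/(1+16/g)$. Take $D_0$ from Lemma \ref{tree}, and then $D$ and $\eps'$ from Proposition \ref{inverse}. Fix an integer $J\geq1$ with $1/J\leq\min\{\eps,\eps'/2\}$. We prove the theorem with $K=2^J$, and we may assume that $m$ is large. Choose $\ell$ so that $Q=2^{\ell D}$ satisfies $Q\leq M^m<2^DQ$. Write $f=f_{G_m}$ and $p=p_{G_m}$, and for integers $h\geq1$ let
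\[
Z_h=\frac1Q\sum_{j=0}^{Q-1}f(j/Q)^h.
\]
Since $0\leq f\leq1$ and $f(0)=1$, the sequence $Z_h$ is non-increasing and takes values in $[1/Q,1]$. Hence there is $h\in\{1,2,4,\dots,2^{J-1}\}$ with
\begin{equation}\label{pigeon}
Z_{2h}\geq Q^{-1/J}Z_h.
\end{equation}
Define a probability measure $\mu$ on $Q^{-1}\Z\cap[0,1)$ by
\[
\mu(t)=\frac{f(t)^h}{QZ_h}.
\]

We first check the hypothesis of Proposition \ref{inverse}. Let $\pi$ be the reduction modulo $Q$ of the $h$-fold convolution $p^{*h}$. The discrete Fourier transform of $\mu$ is $\pi/Z_h$. By Parseval's identity,
\[
\sum_v\pi(v)^2=Z_{2h}\qquad\text{and}\qquad\|\mu\|_2^2=\frac{Z_{2h}}{QZ_h^2}.
\]
Reducing $\mu*\mu$ modulo $1$ merges at most two atoms at a time. Therefore
\[
2\|\mu*\mu\|_2^2\geq\frac{1}{QZ_h^4}\sum_v\pi(v)^4\geq\frac{Z_{2h}^3}{QZ_h^4}=\Big(\frac{Z_{2h}}{Z_h}\Big)^2\|\mu\|_2^2,
\]
where the middle step is Jensen's inequality for the probability vector $\pi$. By \eqref{pigeon}, $\|\mu*\mu\|_2\geq Q^{-\eps'}\|\mu\|_2$ for large $m$. Let $A$ and $A'$ be given by Proposition \ref{inverse}, and write $\mathcal{S}=\mathcal{S}_\eps(A')$.

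Next we show that $f$ is large on $A$. By part (1) of the proposition,
\[
\max_A\mu\geq\|\mu|_A\|_2^2\geq Q^{-2\eps}\|\mu\|_2^2.
\]
Using part (1) again, together with \eqref{pigeon}, every $t\in A$ satisfies
\[
f(t)\geq f(t)^h=QZ_h\,\mu(t)\geq\frac12Q^{-2\eps}\frac{Z_{2h}}{Z_h}\geq\frac12Q^{-3\eps}.
\]
Let $\zeta$ be the uniform probability measure on $A$. By \eqref{conv}, \eqref{coh1} and Corollary \ref{fekete},
\[
\|G_m(\nu_m*\zeta)\|_q\geq\frac14Q^{-6\eps}\|G_m\|_q\gtrsim M^{(\varphi-6\eps)m}.
\]
The left side is unchanged if $A$ is replaced by $A'$. Comparing with Lemma \ref{tree}, we get
\[
2^{D|\mathcal{S}|}\lesssim M^{16\eps m/g}.
\]
Since $Z_{2h}\leq Z_h$, part (2) of the proposition now gives
\[
QZ_h\leq\|\mu\|_2^{-2}\leq Q^\eps2^{D|\mathcal{S}|}\lesssim M^{\eta m}.
\]
Finally,
\[
\int_0^1f^K=p^{*K}(0)\leq p^{*K}(Q\Z)=Z_K\leq Z_h\lesssim M^{-(1-\eta)m},
\]
which proves the theorem. \qed

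\section{Irrational dilations}

Our main result is that, for irrational $\alpha$, the upper bound for the spectrum in Theorem \ref{basic} is attained at every $\theta$. Recall that $\delta_X\leq\delta_Y$.

\begin{thm}\label{main}
If $\alpha$ is irrational, then
\[
\beta^\theta(\alpha)=\frac{1-\delta_Y-\theta\delta_X}{2}
\]
for all $\theta\in[0,1]$.
\end{thm}

The proof is given in the next subsection. Taking $\theta=0$ and using \eqref{lower}, we obtain the uncertainty principle.

\begin{cor}\label{conj}
For every irrational $\alpha$, every $\eps>0$ and all $k\geq1$,
\[
M^{-k(1-\delta_Y)/2}\leq\|T_k(\alpha)\|_\infty\lesssim M^{-k(1-\delta_Y)/2+\eps k}.
\]
In particular, Dyatlov's conjecture holds for every irrational $\alpha$, with any $\beta$ satisfying $\max\{0,1/2-\delta\}<\beta<(1-\delta)/2$.
\end{cor}

The range of $\beta$ is non-empty for all $0<\delta<1$, and no exponent larger than $(1-\delta)/2$ is possible. The examples in \cite{kangabire} show that irrationality cannot be dropped. However, the estimate does extend to rational dilations close to a given irrational one. We need this in the final section.

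\begin{cor}\label{uniform}
Let $\alpha_0$ be irrational and let $\beta<(1-\delta_Y)/2$. There are an open interval $I\ni\alpha_0$ and a constant $C$ such that $\|T_k(\alpha)\|_\infty\leq CM^{-\beta k}$ for all $\alpha\in I$ and $k\geq1$.
\end{cor}

\begin{proof}
Letting $q\to\infty$ in Theorem \ref{split} (2), where the last factor is at most $1$, and using \eqref{norms}, we get
\[
\|T_{n+m}(\alpha)\|_\infty\leq e^{2\pi|\alpha|}\|T_n(\alpha)\|_\infty\|T_m(\alpha)\|_\infty.
\]
By Corollary \ref{conj} there is $L$ such that $e^{2\pi|\alpha|}\|T_L(\alpha)\|_\infty<M^{-\beta L}$ at $\alpha=\alpha_0$. By continuity, this inequality holds on a bounded open interval $I\ni\alpha_0$. Now split $k$ into blocks of length $L$ and a remainder $r<L$, for which $\|T_r\|_\infty\leq M^{r/2}$.
\end{proof}

Our argument does not quantify the error term, and it does not determine the exponent at any rational dilation.

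\begin{ques}
Can the factor $M^{\eps k}$ in Corollary \ref{conj} be replaced by a power of $k$ when $\alpha$ is badly approximable? What is $\beta^0(\alpha)$ for rational $\alpha$?
\end{ques}

\subsection{Proof of Theorem \ref{main}}

Fix $\theta\in(0,1/2]$ and let $q=1/\theta$. Suppose, for a contradiction, that $g>0$. We show that the last factor in Theorem \ref{split} (2), with $m=n$, is exponentially small for infinitely many $n$.

First, the coherence measure of $H_n$ has no large atoms. Every diagonal entry of $H_n$ equals $|X_n|/|Y_n|$. Since $|X_n|\leq|Y_n|$,
\[
\|\diag H_n\|_q=|Y_n|^{\theta}\frac{|X_n|}{|Y_n|}\leq|X_n|^\theta=M^{(\varphi-g)n}.
\]
By \eqref{coh2}, \eqref{norms} and Corollary \ref{fekete},
\begin{equation}\label{atoms}
\max_up_{H_n}(u)\lesssim M^{-gn/2}.
\end{equation}

Next we use irrationality. Let $r$ be a large denominator of a continued fraction convergent of $\alpha$. Then $\dist(\alpha u,\Z)\geq1/(2r)$ for all integers $u$ with $0<|u|<r$. Choose $n$ with $2M^n\leq r<2M^{n+1}$. The points $\alpha u$ with $|u|<M^n$ are then $(4M^{n+1})^{-1}$-separated modulo $1$. Infinitely many $n$ arise in this way, and we consider only these.

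Let $K$ be given by Theorem \ref{flat} with $\eta=g/4$. The function $f_{G_n}^{K/2}$ is a trigonometric polynomial whose frequencies lie in a set of at most $KM^n$ consecutive integers. By \eqref{sieve},
\begin{equation}\label{sample}
\sum_{|u|<M^n}f_{G_n}(\alpha u)^K\leq(K+4M)M^n\int_0^1f_{G_n}^K\lesssim M^{gn/4}.
\end{equation}
The measure $p_{H_n}$ is supported on $\{|u|<M^n\}$. Hence Jensen's inequality, \eqref{atoms} and \eqref{sample} give
\[
\sum_up_{H_n}(u)f_{G_n}(\alpha u)\leq\Big(\sum_up_{H_n}(u)f_{G_n}(\alpha u)^K\Big)^{1/K}\lesssim M^{-gn/(4K)}.
\]
By Theorem \ref{split} (2),
\[
\|G_{2n}\|_q\lesssim\|G_n\|_q^2\,M^{-\theta gn/(4K)}.
\]
Taking logarithms, dividing by $n\log M$ and letting $n\to\infty$ gives $2\varphi\leq2\varphi-\theta g/(4K)$. This is a contradiction.

Therefore $g=0$, and Corollary \ref{fekete} gives the required formula for $\theta\in(0,1/2]$. By Theorem \ref{basic}, the formula extends to $\theta=0$ by continuity. It also holds at $\theta=1$, so it extends to $[1/2,1]$ by concavity and the upper bound in the same theorem. \qed

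\section{Open quantum baker's maps}

Open quantum baker's maps are a standard model of chaotic scattering, see \cite{NZ,DJ}. We use the version from \cite{DJ}. Let $\A=\B$ have dimension $\delta$, and fix a smooth function $\chi:\mathbb{R}\to[0,1]$ with compact support in $(0,1)$. For $N\in M\mathbb{N}$, put $N'=N/M$. Let
\[
\F_N=\big(N^{-1/2}e(-jl/N)\big)_{0\leq j,l<N},\qquad \chi_{N'}=\diag\big(\chi(l/N')\big)_{0\leq l<N'},
\]
and define $\Pi_a:\mathbb{C}^N\to\mathbb{C}^{N'}$ by $\Pi_au(l)=u(aN'+l)$. The open quantum baker's map is
\[
B_N=\F_N^*\sum_{a\in\A}\Pi_a^*\,\chi_{N'}\F_{N'}\chi_{N'}\,\Pi_a.
\]
It satisfies $\|B_N\|_\infty\leq1$. Write $\rho(B_N)$ for its spectral radius. A spectral gap of size $\beta$ means that $\rho(B_N)\leq M^{-\beta}+o(1)$ as $N\to\infty$.

For convex co-compact hyperbolic surfaces whose limit set has dimension $\delta$, Jakobson and Naud \cite{JN} conjectured an essential spectral gap of size $(1-\delta)/2$. The corresponding radius for $B_N$ is $M^{-(1-\delta)/2}=\sqrt{|\A|/M}$. Along powers of $M$, this bound is known for special alphabets \cite{DJ}, and the dilated estimates of \cite{kangabire} also yield spectral gaps for the alphabets considered there. We obtain the bound for every alphabet and most $N$. Write $N=\alpha_NM^k$, where $k$ is an integer and $\alpha_N\in[1,M)$.

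\begin{thm}\label{baker}
If $N\to\infty$ along a sequence in $M\mathbb{N}$ for which $\alpha_N$ converges to an irrational number, then
\[
\limsup\rho(B_N)\leq\sqrt{|\A|/M}.
\]
Moreover, for every $\eta>0$, the set of $N$ with $\rho(B_N)>\sqrt{|\A|/M}+\eta$ has density zero in $M\mathbb{N}$.
\end{thm}

\begin{proof}
The reduction to an uncertainty principle follows \cite{DJ}. We give the details since $N$ need not be a power of $M$. Fix $\eps\in(0,1)$. We write $O(N^{-\infty})$ for a quantity whose norm is $O(N^{-P})$ for every $P$.

Let $l=aN'+l'$ with $0\leq l'<N'$. The column of $B_N$ indexed by $l$ vanishes unless $a\in\A$, in which case
\[
B_N(j,l)=\frac{e(ja/M)\,\chi(l'/N')}{\sqrt{NN'}}\sum_{r\in\Z}\chi(r/N')\,e\big(r(j-Ml')/N\big).
\]
By Poisson summation, for every $P\geq2$ the sum is
\[
O\Big(N'\big(1+N'\dist((j-Ml')/N,\Z)\big)^{-P}\Big).
\]
If $\chi(l'/N')\neq0$, then $Ml'/N$ is bounded away from $0$ and $1$, and so the distance here is $\gtrsim|j-Ml'|/N$. Since $Ml'=Ml-aN$, we get
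\[
|B_N(j,l)|\lesssim(1+|j-Ml+aN|)^{-P}.
\]
Let $B'$ be obtained from $B_N$ by setting to zero the entries with $|j-Ml+aN|>N^\eps$. Then $B_N=B'+O(N^{-\infty})$, and therefore $B_N^k=(B')^k+O(N^{-\infty})$.

If the column of $(B')^k$ indexed by $l_0$ is non-zero, then there are $l_1,\dots,l_k\in[0,N)$ and $a_0,\dots,a_{k-1}\in\A$ with $|l_{i+1}-Ml_i+a_iN|\leq N^\eps$ for each $i<k$. Dividing by $M^{i+1}$ and summing shows that $l_0$ belongs to
\[
S=\{0\leq l<N : \dist(l,\alpha_NX_k)\leq M+N^\eps\}.
\]
Writing $\one_S$ for the coordinate projection onto $S$, we conclude that
\begin{equation}\label{local}
B_N^k=B_N^k\one_S+O(N^{-\infty}).
\end{equation}
The Fourier matrices are symmetric, so the transpose of $B_N$ is $\F_NB_N\F_N^*$. Transposing \eqref{local} gives
\begin{equation}\label{local2}
\F_NB_N^k=\one_S\F_NB_N^k+O(N^{-\infty}).
\end{equation}

Let $u$ be a unit eigenvector of $B_N$ with eigenvalue $\lambda$. We may assume $|\lambda|\geq1/M$, so that $|\lambda|^{-k}\leq N$. By \eqref{local2}, $u=\F_N^*\one_S\F_Nu+O(N^{-\infty})$. By \eqref{local},
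\[
|\lambda|^k\leq\|\one_Su\|+O(N^{-\infty})\leq\|\one_S\F_N^*\one_S\|_\infty+O(N^{-\infty}).
\]

It remains to compare this norm with $\|T_k(\alpha)\|_\infty$, where $\alpha=\alpha_N$. The set $S$ is covered by $O(N^\eps)$ translates modulo $N$ of $S_0=\{\lfloor\alpha x\rfloor:x\in X_k\}$. Translating the rows or columns of a submatrix of $\F_N^*$ does not change its norm. Hence
\[
\|\one_S\F_N^*\one_S\|_\infty\lesssim N^{2\eps}\|\one_{S_0}\F_N^*\one_{S_0}\|_\infty.
\]
The map $x\mapsto\lfloor\alpha x\rfloor$ is injective because $\alpha\geq1$. Writing $\{\cdot\}$ for the fractional part,
\[
\frac{\lfloor\alpha x\rfloor\lfloor\alpha y\rfloor}{N}=\frac{\alpha xy}{M^k}-\{\alpha x\}\frac{\lfloor\alpha y\rfloor}{N}-\frac{\alpha x}{N}\{\alpha y\}.
\]
Two applications of Lemma \ref{phase} give $\|\one_{S_0}\F_N^*\one_{S_0}\|_\infty\leq e^{4\pi}\|T_k(\alpha)\|_\infty$.

Now let $0<\beta<(1-\delta)/2$; if $\delta=1$ there is nothing to prove. By Corollary \ref{uniform}, $|\lambda|^k\lesssim N^{2\eps}M^{-\beta k}$ along our sequence. Thus $\limsup\rho(B_N)\leq M^{-\beta+2\eps}$. Letting $\eps\to0$ and $\beta\to(1-\delta)/2$ proves the first claim.

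For the second claim, let $\mathcal{N}$ be the set in question. By the first claim, the limits of $\alpha_N$ along sequences tending to infinity in $\mathcal{N}$ form a compact set of rational numbers. Given $\tau>0$, cover this set by finitely many open intervals of total length at most $\tau$. For all but finitely many $N\in\mathcal{N}$, the number $\alpha_N$ lies in these intervals. Hence $\mathcal{N}$ has at most $\tau M^{k-1}+O_\tau(1)$ elements in $[M^k,M^{k+1})$. Its upper density in $M\mathbb{N}$ is therefore at most $2\tau$, and $\tau$ was arbitrary.
\end{proof}

Theorem \ref{baker} gives only an upper bound for the spectral radius. It also does not apply to hyperbolic surfaces, because Theorem \ref{split} relies on the product structure $X_{n+m}=X_n+M^nX_m$.

\begin{ques}
Is the radius in Theorem \ref{baker} sharp when $\chi$ equals $1$ on most of $(0,1)$? Is there a version of Theorem \ref{main} for limit sets of Schottky groups?
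\end{ques}

\begin{thebibliography}{99}

\bibitem{araki}
H. Araki. On an inequality of Lieb and Thirring, \emph{Lett. Math. Phys.}, {\bf 19}, (1990), 167--170.

\bibitem{BD}
J. Bourgain and S. Dyatlov. Spectral gaps without the pressure condition, \emph{Ann. of Math.}, {\bf 187}, (2018), 825--867.

\bibitem{dyatlov}
S. Dyatlov. An introduction to fractal uncertainty principle, \emph{J. Math. Phys.}, {\bf 60}, (2019), 081505.

\bibitem{DJ}
S. Dyatlov and L. Jin. Resonances for open quantum maps and a fractal uncertainty principle, \emph{Comm. Math. Phys.}, {\bf 354}, (2017), 269--316.

\bibitem{DJ2}
S. Dyatlov and L. Jin. Dolgopyat's method and the fractal uncertainty principle, \emph{Anal. PDE}, {\bf 11}, (2018), 1457--1485.

\bibitem{DZ}
S. Dyatlov and J. Zahl. Spectral gaps, additive energy, and a fractal uncertainty principle, \emph{Geom. Funct. Anal.}, {\bf 26}, (2016), 1011--1094.

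\bibitem{EH}
S. Eswarathasan and X. Han. Fractal uncertainty principle for discrete Cantor sets with random alphabets, \emph{Math. Res. Lett.}, {\bf 30}, (2023).

\bibitem{fraser}
J. M. Fraser. The Fourier spectrum and sumset type problems, \emph{Math. Ann.}, {\bf 390}, (2024); arXiv:2210.07019.

\bibitem{hochman}
M. Hochman. On self-similar sets with overlaps and inverse theorems for entropy, \emph{Ann. of Math.}, {\bf 180}, (2014), 773--822.

\bibitem{JN}
D. Jakobson and F. Naud. On the critical line of convex co-compact hyperbolic surfaces, \emph{Geom. Funct. Anal.}, {\bf 22}, (2012), 352--368.

\bibitem{kangabire}
A. Kangabire. Bounds on the fractal uncertainty exponent and a spectral gap, preprint, (2025).

\bibitem{king}
C. King. Maximal $p$-norms of entanglement breaking channels, \emph{Quantum Inf. Comput.}, {\bf 3}, (2003), 186--190.

\bibitem{montgomery}
H. L. Montgomery. The analytic principle of the large sieve, \emph{Bull. Amer. Math. Soc.}, {\bf 84}, (1978), 547--567.

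\bibitem{NZ}
S. Nonnenmacher and M. Zworski. Distribution of resonances for open quantum maps, \emph{Comm. Math. Phys.}, {\bf 269}, (2007), 311--365.

\bibitem{shmerkin}
P. Shmerkin. On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions, \emph{Ann. of Math.}, {\bf 189}, (2019), 319--391.

\end{thebibliography}

\end{document}
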